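\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\widehat{\mathbb{Z}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Tr}{Tr}
\title{Anabelian rigidity of hyperbolic polycurves over $\overline{\F}_p$}
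\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a proper hyperbolic polycurve of any dimension over $\overline{\F}_p$ is determined up to universal homeomorphism by its \'etale fundamental group, with no Galois action given. It is so determined among all aspherical normal projective varieties, and every isomorphism of fundamental groups is a limit of geometric ones.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $p$ be a prime number, $k$ an algebraic closure of $\F_p$, and $R$ a strictly henselian discrete valuation ring with residue field $k$. We write $G^{p'}$ for the maximal prime-to-$p$ quotient of a profinite group $G$. A \emph{proper hyperbolic polycurve} is a scheme obtained from its base by successive smooth proper fibrations in geometrically connected curves of genus at least $2$.

Serre and Tate showed that good reduction of an abelian variety can be read from the action of inertia on its Tate module \cite{ST}. Oda and Tamagawa found the analogue for hyperbolic curves, with the fundamental group in place of the Tate module \cite{Oda,T1}. Nagamachi extended it to hyperbolic polycurves under assumptions on the residue characteristic \cite{Nag}. These criteria decide whether a smooth model exists. Here we ask whether the fundamental group also tells us \emph{which variety the special fiber is}.

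If $\mathfrak{Y}$ is a proper hyperbolic polycurve over $R$, then $\pi_1(\mathfrak{Y})=\pi_1(\mathfrak{Y}_k)$. The prime-to-$p$ quotient of this group agrees with that of the geometric generic fiber (cf.\,\cite[Theorem 9.3]{Nag}) and does not vary in smooth proper families. The question is therefore whether a polycurve over $k$ is determined by its full fundamental group.

Over sub-$p$-adic fields, hyperbolic polycurves are determined by their fundamental groups together with the outer Galois action. This is due to Mochizuki in dimension at most $2$ \cite{Mo1}, Hoshi in dimension at most $4$ \cite{Ho}, and Carlson in general \cite{Car}; see also \cite{SS}. Over $k$ no Galois action is given. Tamagawa conjectured that curves are nevertheless determined by their fundamental groups (cf.\,\cite{T2}, \cite{Ya}). He proved this for the tame fundamental group in genus $0$ \cite{T3}, and Sarashina treated once-punctured elliptic curves \cite{Sar}. For proper hyperbolic curves over $k$, work of Raynaud, Pop--Sa\"idi, and Tamagawa shows that only finitely many share a given fundamental group \cite{Ra2,PS,T4}.

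For a prime $l\neq p$, call a variety $X$ over $k$ \emph{$l$-aspherical} if $\varinjlim H^j(X',\F_l)=0$ for all $j>0$, where $X'$ runs over its pointed connected finite \'etale coverings. Proper hyperbolic polycurves are $l$-aspherical (Lemma \ref{basic}). Our main result holds in every dimension and for every $p$.

\begin{thm}\label{main}
Let $Y$ be a proper hyperbolic polycurve over $k$. Let $X$ be a normal projective variety over $k$ which is $l$-aspherical for some $l\neq p$, for example a second proper hyperbolic polycurve. We compare two conditions.
\begin{description}
\item[(A)] There is a $k$-morphism $X\to Y$ which is a universal homeomorphism.
\item[(B)] The profinite groups $\pi_1(X)$ and $\pi_1(Y)$ are isomorphic.
\end{description}
\begin{enumerate}
\item (A) and (B) are equivalent.
\item The outer isomorphisms induced by the morphisms in (A) are dense in the profinite set of all outer isomorphisms $\pi_1(X)\to\pi_1(Y)$.
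\item Suppose that $Y$ is an iterated Kodaira fibration (cf.\,Definition \ref{poly}). Then every outer isomorphism $\pi_1(X)\to\pi_1(Y)$ is induced by a universal homeomorphism of schemes $X\to Y$, unique up to powers of the absolute Frobenius.
\end{enumerate}
\end{thm}

In particular, $\pi_1(\mathfrak{Y})$ determines the special fiber of $\mathfrak{Y}$ up to universal homeomorphism. We argue by induction along the fibrations of $Y$. The induction needs the following two statements on curves. We know of no proof of either in the literature, and we prove both.

\begin{thm}\label{curves}
\begin{enumerate}
\item For proper hyperbolic curves $C_1,C_2$ over $k$, every outer isomorphism $\pi_1(C_1)\to\pi_1(C_2)$ is induced by a unique isomorphism of schemes.
\item Let $V$ be a smooth projective variety over $k$, $K$ the perfect closure of $k(V)$, $\cC\to V$ a non-isotrivial proper hyperbolic curve, and $C'$ a proper hyperbolic curve over $K$. Every outer isomorphism $\pi_1(C'_{\Kb})^{p'}\to\pi_1(\cC_{\Kb})^{p'}$ which commutes with $G_K=\Gal(\Kb/K)$ is induced by a $K$-isomorphism $C'^{(p^i)}\cong\cC_K$ for some $i\in\Z$.
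\end{enumerate}
\end{thm}

Here the fundamental groups of Frobenius twists are identified by the relative Frobenius.

\begin{rem}
Universal homeomorphisms preserve $\pi_1$. This gives (A) $\Rightarrow$ (B), and it shows that we cannot ask for an isomorphism in (A). The example $X=Y\times\mathbb{P}^1$ shows that asphericity is needed. Limits are needed in Theorem \ref{main}.2 because the factors of a product can be twisted by unrelated automorphisms of $k$. We do not treat non-proper polycurves or algebraically closed fields larger than $k$.
\end{rem}

The proof has three main ingredients.

\begin{enumerate}
\item \underline{Theta divisors and fields of definition}

As in \cite{Ra2,PS,T4}, we start from Raynaud's theta divisor $\Theta$. For a torsion point $x$ of the Jacobian, the fundamental group only tells us whether some $p^ix$ lies on $\Theta$. We show that this still distinguishes codimension $1$ from codimension $2$. It therefore detects whether a Galois element moves a slice of $\Theta$.

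\item \underline{Recovering Frobenius}

Combining this with an equidistribution theorem, we show that an automorphism of the fundamental group of a non-hyperelliptic curve is inner if it acts trivially on almost all Tate modules. Jordan's theorem then forces powers of any two candidates for Frobenius to commute. This lets us apply the anabelian theorems over finite fields.

\item \underline{Recovering the fibrations}

In characteristic $p$ the homotopy sequence of a family of curves need not be left exact (cf.\,\cite[Section 5]{Nag}). We control the fibers through cohomology instead, using the fact that a nonzero constructible complex on a proper hyperbolic polycurve is never acyclic.
\end{enumerate}

Section \ref{review} recalls results on curves. Section \ref{first} reduces Theorem \ref{main} to two propositions. Section \ref{frob} recovers Frobenius, Section \ref{dimone} proves Theorem \ref{curves}, and Section \ref{higher} finishes the proof of Theorem \ref{main}. Three appendices, independent of Sections \ref{first}--\ref{higher}, treat torsion points, Frobenius eigenvalues, and fibrations over curves.

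\section{Fundamental groups of hyperbolic curves}\label{review}
Varieties are integral, and coverings are connected finite \'etale. The letter $l$ denotes a prime different from $p$, and $\ZZ'=\prod_{l\neq p}\Z_l$. For a prime $s$, let $\Gamma_s$ be the pro-$s$ part of $\Gal(k/\F_p)$. It acts on any object defined over a finite field of degree prime to $s$.

\begin{dfn}
For an abelian variety $A$, write $A\{p'\}$ for the group of geometric torsion points of order prime to $p$. A geometric point $x$ of $A$ \emph{avoids} a subset $E$ if $p^ix\notin E$ for all $i\geq0$.
\end{dfn}

Let $C$ be a proper hyperbolic curve of genus $g$ over an algebraically closed field containing $k$. Let $J$ be its Jacobian, with principal polarization $\theta$. Let $\Delta$ be either $\pi_1(C)$ or $\pi_1(C)^{p'}$. An open subgroup $U\subset\Delta$ defines a covering $C_U$, of genus $g_U$ and with Jacobian $J_U$, and $H^*(U,\Z/l^n)=H^*(C_U,\Z/l^n)$.

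If $U$ is normal, a nontrivial element of $\Delta/U$ has trace $2$ on $H^1(U,\Q_l)$. So this action is faithful, and open subgroups of $\Delta$ have trivial centralizer. If $U\subset[\Delta,\Delta]\Delta^l$, then $C_U$ is not hyperelliptic, because $\mathrm{PGL}_2$ contains no $(\Z/l)^3$.

For a proper hyperbolic curve $\cC$ over a smooth variety $V$ over a field of characteristic $p$, a quotient $\pi_1(\cC)^{(p')}$ of $\pi_1(\cC)$ fits into an exact sequence
\begin{equation}\label{hes}
1\to\pi_1(\cC_v)^{p'}\to\pi_1(\cC)^{(p')}\to\pi_1(V)\to1
\end{equation}
for every geometric point $v$, compatibly with specialization (cf.\,\cite[Section 2]{St2} and \cite[Proposition 3.3]{Nag}).

A morphism of schemes $u$ between proper $k$-varieties acts on constants by $c\mapsto c^{p^{\epsilon(u)}}$ for a unique $\epsilon(u)\in\ZZ$. The absolute Frobenius has $\epsilon=1$ and acts trivially on $\pi_1$. For curves,
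\begin{equation}\label{eps}
u^*\text{ acts on }H^2(-,\ZZ')=\ZZ'(-1)\text{ by }\deg(u)\,p^{-\epsilon(u)}.
\end{equation}
The map $\ZZ\to(\ZZ')^\times$, $\epsilon\mapsto p^\epsilon$, is injective.

\begin{prop}[Mochizuki \cite{Mo2}, Sa\"idi--Tamagawa \cite{SaT}]\label{finite}
Let $C_1,C_2$ be proper hyperbolic curves over $\F_q$. Every outer isomorphism $\pi_1(C_{1,k})\to\pi_1(C_{2,k})$ (resp.\,$\pi_1(C_{1,k})^{p'}\to\pi_1(C_{2,k})^{p'}$) which commutes with Frobenius is induced by a unique isomorphism of schemes $C_{1,k}\to C_{2,k}$.
\end{prop}

The references state this for arithmetic fundamental groups, to which our isomorphisms extend by center-freeness. Uniqueness follows from (\ref{eps}) and the faithful action of $k$-automorphisms on $H^1$.

Let $F$ be the absolute Frobenius of $C$ and $\mathcal{B}=F_*\mathcal{O}_C/\mathcal{O}_C$. The formation of $\mathcal{B}$ commutes with \'etale pull-back. Raynaud proved that the determinant of cohomology defines a divisor
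$$\Theta=\{L\in J\mid H^0(C,\mathcal{B}\otimes L)\neq0\},$$
which is symmetric and numerically equivalent to $(p-1)\theta$ \cite[Section 4]{Ra1}. We write $\Theta_U\subset J_U$ for the divisor attached to $C_U$.

Kummer theory identifies $J\{p'\}$ with $\Hom(\Delta,k^\times)$. Fix an embedding $\overline{\Q}\subset\overline{\Q}_l$ and a $p$-adic valuation of $\overline{\Q}$ with residue field $k$. Let $\tilde x$ be the Teichm\"uller lift of $x\in\Hom(\Delta,k^\times)$. The \emph{slopes} of a Frobenius over $\F_q$ are the valuations of its eigenvalues, normalized so that $q$ has valuation $1$.

\begin{prop}\label{ordinary}
For $C$ over $k$ and $0\neq x\in J\{p'\}$, the following are equivalent.
\begin{enumerate}
\item $x$ avoids $\Theta$.
\item $\dim_kH^1(\pi_1(C),x)=g-1$.
\item The slopes on $H^1(C,\tilde x)$ are $0$ and $1$, each with multiplicity $g-1$.
\end{enumerate}
\end{prop}

\begin{proof}
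Let $L$ be the line bundle of $x$. By Artin--Schreier theory, the dimension in 2 is the stable rank of the sequence of Frobenius maps $H^1(L^{p^i})\to H^1(L^{p^{i+1}})$ (cf.\,\cite{T3}). These spaces have dimension $g-1$, and the $i$-th kernel is $H^0(\mathcal{B}\otimes L^{p^i})$. This gives $1\Leftrightarrow2$. By the trace formula modulo $p$ \cite[Fonctions $L$ mod $\ell^n$ et mod $p$]{SGA}, the same dimension is the multiplicity of the slope $0$. Poincar\'e duality and the symmetry of $\Theta$ give $2\Leftrightarrow3$.
\end{proof}

\section{First reduction}\label{first}
In this section we fix $l$ and reduce Theorem \ref{main} to Propositions \ref{product} and \ref{construct}.

\begin{dfn}\label{poly}
A \emph{sequence of parameterizing morphisms} of a proper hyperbolic polycurve $Y$ over $k$ is a factorization
$$Y=Y_n\to Y_{n-1}\to\dots\to Y_0=\Spec k$$
into proper hyperbolic curves. We call $Y$ an \emph{iterated Kodaira fibration} if it has such a sequence with $Y_i\to Y_{i-1}$ non-isotrivial for all $i\geq2$. Curves are included.
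\end{dfn}

A covering of $Y$ inherits a sequence of parameterizing morphisms by Stein factorization. A hyperbolic curve over an algebraically closed field descends to $k$ if and only if one of its coverings does. Hence coverings of iterated Kodaira fibrations are again iterated Kodaira fibrations.

\begin{lem}\label{basic}
Let $Y$ be a proper hyperbolic polycurve over $k$.
\begin{enumerate}
\item $Y$ is $l$-aspherical.
\item Open subgroups of $\pi_1(Y)$ have trivial centralizer.
\item If $\cQ\in D^b_c(Y,\F_l)$ and $R\Gamma(Y,\cQ)=0$, then $\cQ=0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $Y'$ be a covering of $Y$. By (\ref{hes}), every prime-to-$p$ Galois covering of a fiber of $Y'\to Y'_{n-1}$ occurs as a fiber of a further covering. So the higher direct images of $\F_l$ under $Y'\to Y'_{n-1}$ vanish in the limit. Now use induction on $n$.

2. This is Gottlieb's argument. Suppose that $\delta\neq1$ centralizes an open normal subgroup $U$, which we may take not to contain $\delta$. Then $\delta$ acts on the covering $Y_U$ without fixed points, and trivially on $H^*(Y_U,\Q_l)=H^*(U,\Q_l)$. The Lefschetz formula gives $\chi(Y_U)=0$. But $\chi(Y_U)$ is a product of Euler characteristics of hyperbolic curves.

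3. By proper base change and induction we may assume that $Y$ is a curve. A perverse sheaf on $Y$ has cohomology only in degrees $-1,0,1$. So the terms $H^0(Y,{}^p\cH^j\cQ)$ survive in the perverse spectral sequence, and they must vanish. Thus $\chi(Y,{}^p\cH^j\cQ)\leq0$. In genus at least $2$, the Grothendieck--Ogg--Shafarevich formula shows that every simple perverse sheaf has $\chi>0$. Hence all ${}^p\cH^j\cQ$ are zero.
\end{proof}

The next lemma is in the spirit of the questions of \cite{BK}.

\begin{lem}\label{fibers}
Let $f:X\to B$ be a $k$-morphism from an $l$-aspherical proper variety to a proper hyperbolic polycurve. Suppose that $\pi_1(X)\to\pi_1(B)$ is surjective, with kernel $N$. If $f$ is smooth, or if $H^*(N,\F_l)$ is finite, then $H^*(N,\F_l)\cong H^*(X_b,\F_l)$ for every geometric point $b$ of $B$.
\end{lem}

\begin{proof}
Let $\tilde B$ be the universal covering of $B$. By asphericity, $H^*(N,\F_l)=H^*(X\times_B\tilde B,\F_l)$. If $f$ is smooth, the sheaves $R^jf_*\F_l$ become constant on the acyclic scheme $\tilde B$, and the assertion follows.

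Suppose that $H^*(N,\F_l)$ is finite. The complex $R\Gamma(N,\F_l)$ of $\pi_1(B)$-modules defines $\mathcal{N}\in D^b_c(B,\F_l)$. The morphisms from the \'etale topoi to the finite \'etale topoi give a base change map $\mathcal{N}\to Rf_*\F_l$. Since $B$ and $X$ are $l$-aspherical, on global sections this is the isomorphism
$$R\Gamma(\pi_1(B),R\Gamma(N,\F_l))=R\Gamma(\pi_1(X),\F_l)\to R\Gamma(X,\F_l).$$
Its cone is therefore zero by Lemma \ref{basic}.3.
\end{proof}

\begin{lem}\label{unique}
\begin{enumerate}
\item Over an algebraically closed field, two non-constant morphisms from a normal projective variety to a proper hyperbolic curve are equal if they induce the same map on $H^1(-,\Q_l)$.
\item Let $X,Y$ be as in Theorem \ref{main}. If two universal homeomorphisms of schemes $f_1,f_2:X\to Y$ induce the same outer isomorphism, they differ by a power of the absolute Frobenius. In particular, they are equal if both are $k$-linear.
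\end{enumerate}
\end{lem}

\begin{proof}
1. The two maps to the Jacobian differ by a translation. This translation preserves the curve, so it is trivial.

2. Take a smooth projective curve mapping to $X$ on which $X\xrightarrow{f_1}Y\to Y_1$ is not constant. By (\ref{eps}), $p^{\epsilon(f_1)-\epsilon(f_2)}$ is a positive rational number. It is a unit at every prime other than $p$, so $\epsilon(f_1)-\epsilon(f_2)\in\Z$. After composing with Frobenius and changing the $k$-structure of $X$, we may assume that both maps are $k$-linear.

Suppose that the two maps $X\to Y_i$ agree. Let $Z$ be the normalization of their reduced geometric generic fiber, and let $C$ be the geometric generic fiber of $Y_{i+1}\to Y_i$. Joining base points by a path in $C$, we get two surjections $\pi_1(X)\to\pi_1(Y_{i+1})$ over $\pi_1(Y_i)$. They are conjugate by an element whose image in $\pi_1(Y_i)$ is central, hence trivial. By (\ref{hes}), the two maps $\pi_1(Z)\to\pi_1(C)^{p'}$ are conjugate. So the two maps $X\to Y_{i+1}$ agree by assertion 1.
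\end{proof}

The next two propositions are proved in Section \ref{higher}.

\begin{prop}\label{product}
A proper hyperbolic polycurve $Y$ over $k$ has a Galois covering $Y'=P_1\times\dots\times P_r$, with each $P_j$ an iterated Kodaira fibration, on which the Galois group acts factor by factor.
\end{prop}

\begin{prop}\label{construct}
Let $X,Y$ be as in Theorem \ref{main} and $\phi:\pi_1(X)\to\pi_1(Y)$ an isomorphism. Let $Y\to P$ be a smooth proper morphism with connected fibers to an iterated Kodaira fibration. Then the composite $\pi_1(X)\to\pi_1(P)$ is induced by a morphism of schemes $X\to P$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, assuming Propositions \ref{product} and \ref{construct}]
Let $\phi:\pi_1(X)\to\pi_1(Y)$ be an isomorphism. Take $Y'$ as in Proposition \ref{product}, with Galois group $G$. Let $X'$ be the corresponding covering of $X$ and $\phi'$ the restriction of $\phi$ to $\pi_1(X')$. Proposition \ref{construct} gives morphisms of schemes $f_j:X'\to P_j$.

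Fix models of the $P_j$ and their $G$-actions over a finite field, and let $\F_q$ be an extension of this field. After composing $f_j$ with a power of Frobenius and with a suitable $\tau_j\in\Gal(k/\F_q)$ acting on $P_j$, we have $\epsilon(f_j)=0$. We obtain a $k$-morphism $f':X'\to Y'$ inducing $\tau\phi'$, where $\tau=\prod\tau_j$ acts on $\pi_1(Y')=\prod\pi_1(P_j)$.

By Lemma \ref{fibers} with $N=1$, each geometric fiber of $f'$ has the cohomology of a point. Being proper, it is a point. So $f'$ is a universal homeomorphism. The outer automorphism $\tau$ commutes with $G$, so $f'$ is $G$-equivariant by Lemma \ref{unique}.2. It descends to a universal homeomorphism $f:X\to Y$ over $k$. This proves assertion 1.

As $\F_q$ increases to $k$, $\tau$ tends to the identity. Thus suitable representatives of $f_*$ converge to $\phi$ on $\pi_1(X')$. By Lemma \ref{basic}.2, $\phi$ is their only accumulation point in the compact set $\Isom(\pi_1(X),\pi_1(Y))$. This proves assertion 2.

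For assertion 3, take $Y'=Y=P_1$. The original $f_1$ induces $\phi$, and it is a universal homeomorphism because $f'$ is one. Uniqueness is Lemma \ref{unique}.2.
\end{proof}

\section{Recovering Frobenius}\label{frob}
In this section $C$ is a proper hyperbolic curve over $k$, with the notation of Section \ref{review}. An automorphism $\alpha$ of $\Delta$ induces isomorphisms
$$\alpha_*:J_U\{p'\}\to J_{\alpha U}\{p'\},\qquad x\mapsto x\circ\alpha^{-1},$$
which are compatible with pull-back.

\begin{dfn}
A closed subset $E\subset\Theta_U$ is \emph{negligible} if none of its irreducible components is a divisor whose class pulls back to an ample class on $J$. We call $\alpha$ \emph{$\Theta$-compatible} if for each open $U$ there is a negligible $E_U$ with the following property: if $0\neq x\in J_U\{p'\}$ lies on $\Theta_U$ and avoids $E_U$, then $\alpha_*x$ does not avoid $\Theta_{\alpha U}$.
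\end{dfn}

If $\Delta=\pi_1(C)$, every automorphism is $\Theta$-compatible with $E_U=\emptyset$, by Proposition \ref{ordinary}. Nonempty $E_U$ will occur for curves over function fields.

We first find coverings on which the components of the theta divisor are under control. Let $N\neq p$ be a prime, $0\neq\chi\in J[N]$, $H=\Ker\chi$, and $h:J\to J_H$ the pull-back. Call $\chi$ \emph{good} if, for every irreducible component $Z$ of $\Theta_H$, either $Z$ is stable under translation by $h(J)$ or $h^*Z$ is ample.

\begin{lem}\label{good}
As $N\to\infty$, all but $O(N^{2g-1})$ elements of $J[N]$ are good.
\end{lem}

\begin{proof}
For a divisor $D$ on a Jacobian, let $e_D$ be the endomorphism attached to it by the principal polarization. There are finitely many $D$ with $0\leq D\leq\Theta$. Take $N$ larger than the multiplicities of $\Theta$, and so large that each such $e_D\notin\Z$ is non-scalar on $J[N]$. Discard the eigenvectors of these non-scalar $e_D$. Also discard those $\chi$ for which two of the translates $\Theta+j\chi$, $j\in\Z/N$, have a common component. By Lemma \ref{count}, we have discarded $O(N^{2g-1})$ elements.

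Let $\chi$ be one of the others. The projection formula gives
$$h^*\Theta_H=\sum_{j\in\Z/N}(\Theta+j\chi).$$
For a component $Z$ of $\Theta_H$, the divisor $h^*Z$ is stable under $\Ker h=\langle\chi\rangle$. So $h^*Z=\sum_j(D+j\chi)$ with $0\leq D\leq\Theta$. If $D=0$, the effective divisor $Z$ is numerically trivial on $h(J)$, hence stable under $h(J)$.

Suppose that $D\neq0$. The conjugates of $Z$ under $\Delta/H$ have the same pull-back, and $ND\not\leq\Theta$. So $Z$ is $\Delta/H$-invariant. Then $e_Z$ commutes with $\Delta/H$ and preserves $h(J)$, the identity component of the fixed subgroup. The dual $h^\dagger$ satisfies $h^\dagger h=N$ and $h^\dagger e_Zh=Ne_D$. It follows that $e_Zh=he_D$, so $e_D\chi\in\langle\chi\rangle$. By our choice of $\chi$, $e_D$ is an integer. It is positive since $D\neq0$, so $h^*Z$ is ample.
\end{proof}

In the next three statements we assume:
\begin{itemize}
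\item[$(*)$] $\alpha$ is $\Theta$-compatible, and there is a finite set of primes $S\ni p$ such that $\alpha_*$ fixes every point of $J$ of order prime to $S$.
\end{itemize}

\begin{prop}\label{sylow}
Assume $(*)$, and let $U\subset\Delta$ be open and characteristic. For all sufficiently large primes $l$ and $s$, the map $\alpha_*$ preserves $J_U[l]^{\Gamma_s}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{good} to $C_U$ and choose $\chi\in J_U[N]$ with both $\chi$ and $\alpha_*\chi$ good. Put $H=\Ker\chi\subset U$, $A=J_H$, $A'=J_{\alpha H}$, $\Theta'=\Theta_{\alpha H}$, and $E=E_H$. Denote the pull-back maps by
$$h:J_U\to A,\quad h':J_U\to A',\quad f:J\to A,\quad f':J\to A'.$$
The divisorial components of $E$ are stable under $f(J)$. Since $\Theta_H$ is ample, it has a component $Z$ with $f^*Z$ ample. Fix a prime $r\neq p$ and add it to $S$.

Take $s\notin S$ larger than $g$ and than $(f^*Z\cdot\theta^{g-1})$. We also require that all the geometric data above be defined over a field of degree prime to $s$, and that $\Gamma_s$ act trivially on $A[r^\infty]$ and $A'[r^\infty]$. Only finitely many $x\in J_U(k)$ satisfy $Z_1+h'(x)=Z_2$ for components $Z_1,Z_2$ of $\Theta'$ with $h'^*Z_1$ ample. Take $l\notin S$ larger than their orders.

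Suppose that $t\in J_U[l]^{\Gamma_s}$ and that $\delta=\sigma\alpha_*t-\alpha_*t\neq0$ for some $\sigma\in\Gamma_s$. Put
$$E'=\bigcup_{c\in\F_l^\times}\Theta'\cap(\Theta'-c\,h'(\delta)).$$
By the choice of $l$, the divisorial components of $E'$ are stable under $f'(J)$. Hence, for $z\in A$ and $z'\in A'$ outside proper closed subsets,
\begin{itemize}
\item[(a)] $f^{-1}(E-z)$ and $f'^{-1}(E'-z')$ have codimension at least $2$ in $J$;
\item[(b)] $f^{-1}(Z-z)$ is a divisor all of whose components are ample.
\end{itemize}
To see (b), note that $\{(z,y)\mid z+f(y)\in Z\}\cong Z\times J$ is irreducible. The components of its geometric generic fiber over $A$ are Galois conjugate, hence numerically equivalent. They are ample because $f^*Z$ is.

Apply Lemma \ref{count} to $A[r^n]$ and $A'[r^n]$ for large $n$. It gives $0\neq w\in A[r^\infty]$ such that, with $z=h(t)+w$, every pair $(p^iz,p^i\alpha_*z)$ satisfies (a) and (b). The finite union
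$$W=\bigcup_{i\geq0}\left(f^{-1}(E-p^iz)\cup f'^{-1}(E'-p^i\alpha_*z)\right)$$
has codimension at least $2$. Let $D$ be a component of $f^{-1}(Z-z)$. This divisor is $\Gamma_s$-stable and has fewer than $s$ components, so $D$ is $\Gamma_s$-stable. Proposition \ref{avoid} gives $y\in D(k)^{\Gamma_s}$, of order prime to $S$, which avoids $W$.

Put $x=z+f(y)$. It lies on $\Theta_H$ and avoids $E$, and it is nonzero because its $r$-primary part is $w$. By $\Theta$-compatibility, $p^i\alpha_*x\in\Theta'$ for some $i$. By $(*)$,
$$\alpha_*x=\alpha_*z+f'(y)=h'(\alpha_*t)+\alpha_*w+f'(y).$$
Applying $\sigma$, we find $p^i\alpha_*x+p^ih'(\delta)\in\Theta'$. Thus $p^i\alpha_*x\in E'$, and so $p^iy\in W$. This contradicts the choice of $y$.
\end{proof}

The next argument is modeled on the support problem (cf.\,\cite{CS}).

\begin{lem}\label{eigen}
Assume $(*)$. For every representation $\rho$ of $\Delta$ over $\overline{\Q}$ with finite image, the Frobenius eigenvalues on $H^1(C,\rho)$ and $H^1(C,\rho\circ\alpha)$ agree up to roots of unity.
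\end{lem}

\begin{proof}
Let $\rho$ factor through $G=\Delta/U$, with $U$ characteristic. Choose $\F_q$ over which $C_U$ and the action of $G$ are defined. Let $\Lambda$ be the set of eigenvalues of the Frobenius endomorphism $\varphi$ of $J_U$. Enlarging $q$, we may assume that the multiplicative group $\mathcal{A}$ generated by $\Lambda$ is torsion-free. Two distinct elements of $\Lambda$ are then multiplicatively independent, since both have absolute value $\sqrt q$.

Fix $\lambda\in\Lambda$, and choose a homomorphism $\mathcal{A}\to\Z$ which kills $\lambda$ and no other element of $\Lambda$. Put $L=\Q(\Lambda)$. For a large prime $s$, Kummer theory gives
$$\Gal(L(\mu_{s^2},\mathcal{A}^{1/s})/L(\mu_s))\cong\Z/s\times\Hom(\mathcal{A},\mu_s).$$
By Chebotarev's theorem, there are infinitely many degree one primes $\mathfrak{l}\mid l$ of $L(\mu_s)$ such that $l\not\equiv1\pmod{s^2}$ and $\lambda$ is the only element of $\Lambda$ which is an $s$-th power modulo $\mathfrak{l}$. Equivalently, it is the only one of order prime to $s$ modulo $\mathfrak{l}$. Since $\varphi$ is semisimple, for large such $l$ the space $J_U[l]^{\Gamma_s}$ is the image of the projector
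$$e_\lambda=\prod_{\mu\in\Lambda\setminus\{\lambda\}}\frac{\varphi-\mu}{\lambda-\mu}.$$
The map $\alpha_*$ intertwines $\gamma\in G$ with $\alpha(\gamma)$. So Proposition \ref{sylow} shows that the elements $\Tr(\gamma e_\lambda)$ and $\Tr(\alpha(\gamma)e_\lambda)$ of $L$ are congruent modulo infinitely many primes, hence equal. Thus each Frobenius eigenspace of $H^1(C_U,\overline{\Q}_l)$ is isomorphic, as a representation of $G$, to its twist by $\alpha$. Tensor with $\rho$ and take invariants.
\end{proof}

\begin{prop}\label{inner}
Assume $(*)$, and suppose that $C$ is not hyperelliptic. Then $\alpha$ is inner.
\end{prop}

\begin{proof}
Let $\rho$ be an irreducible representation with finite image. For a character $\chi$ of order prime to $S$, we have $(\rho\otimes\chi)\circ\alpha=(\rho\circ\alpha)\otimes\chi$. By Lemma \ref{eigen} and Proposition \ref{Lfunction}, $\rho\circ\alpha\cong\rho$.

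Let $U$ be open and characteristic, $G=\Delta/U$, and $l>|G|$. The representations induced from $x\in\Hom(U,\mu_l)$ and from $\alpha_*x$ are isomorphic, so $\alpha_*x\in Gx$. An $\F_l$-vector space is not a union of $|G|$ proper subspaces. Hence $\alpha_*$ acts on $\Hom(U,\mu_l)$ as a single $\gamma\in G$. The action of $G$ on this space is faithful, so $\alpha$ induces conjugation by $\gamma$ on $G$. The assertion follows by compactness.
\end{proof}

\begin{thm}\label{rigid}
Let $\varphi\in\Out(\Delta)$ be the Frobenius of a model of $C$ over a finite field, and let $O\subset\Out(\Delta)$ be a closed subgroup containing $\varphi$. Let $U_0\subset\Delta$ be open and characteristic, with $C_{U_0}$ not hyperelliptic. Suppose that every automorphism with class in $O$ restricts to a $\Theta$-compatible automorphism of $U_0$. If $\psi\in O$ acts on $H^2(\Delta,\ZZ')$ as $\varphi$ does, then $\psi^m=\varphi^m$ for some $m\geq1$.
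\end{thm}

\begin{proof}
Let $\tilde O\subset\Aut(\Delta)$ be the inverse image of $O$, and put $H=\tilde O/U_0$ and $n=2g_{U_0}$. Since $U_0$ has trivial centralizer, $H$ embeds in $\Out(U_0)$. By Proposition \ref{inner}, the action on Tate modules gives an injection
\begin{equation}\label{inj}
H\hookrightarrow\prod_{l\notin S}\mathrm{GL}_n(\Z_l)
\end{equation}
for \emph{every} finite set $S\ni p$.

By Jordan's theorem, there is $M\geq1$ such that $M$-th powers commute in every finite subgroup of $\mathrm{GL}_n$ in characteristic $0$. Let $\overline H$ be a finite quotient of $H$, and let $S$ consist of $p$ and the primes dividing $|\overline H|$. A minimal closed subgroup $H_1\subset H$ surjecting onto $\overline H$ is a Frattini cover of $\overline H$, so its order involves only primes in $S$. Its image in each factor of (\ref{inj}) is therefore finite. So $M$-th powers commute in $H_1$, and hence in $\overline H$. As $\overline H$ was arbitrary, they commute in $H$ and in $O$.

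Thus $\psi^M$ commutes with $\varphi^M$. By Proposition \ref{finite}, $\psi^M$ is induced by an automorphism of the scheme $C$. By (\ref{eps}), $\psi^M\varphi^{-M}$ is induced by a $k$-automorphism, so it has finite order. Since it commutes with $\varphi^M$, the theorem follows.
\end{proof}

\section{The case of curves}\label{dimone}

\begin{proof}[Proof of Theorem \ref{curves}.1]
Choose models over a common finite field, with Frobenius elements $\varphi_1,\varphi_2$. Given an isomorphism $\phi$, apply Theorem \ref{rigid} to $O=\Out(\pi_1(C_1))$ and $\psi=\phi^{-1}\varphi_2\phi$. We get $\phi\varphi_1^m=\varphi_2^m\phi$, and Proposition \ref{finite} applies.
\end{proof}

For the rest of this section, let $\cC\to V$ be as in Theorem \ref{curves}.2. Fix $v\in V(k)$ and identify $\Delta=\pi_1(\cC_v)^{p'}$ with $\pi_1(\cC_{\Kb})^{p'}$ by specialization. The symbols $J_U,\Theta_U$ refer to the fiber at $v$. Put $\Pi=\pi_1(\cC)^{(p')}$.

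For $U\subset\Delta$ open and $0\neq x\in J_U\{p'\}$, there is an open $\Pi_1\subset\Pi$ with $\Pi_1\cap\Delta=U$ to which $x$ extends. It defines a proper hyperbolic curve over a covering $V_1$ of $V$. The $\Pi_1/U$-module $H^1(U,\tilde x)$ is a lisse sheaf $\cH_x$ on $V_1$. Descending the curve and the character to a finite field, we can speak of the slopes of $\cH_x$ at closed points.

\begin{lem}[cf.\,\cite{Sa}]\label{infinite}
For some open $U\subset\Delta$, the monodromy on $H^1(U,\Q_l)$ is infinite. In particular, $\pi_1(V)$ has infinite image in $\Out(\Delta)$.
\end{lem}

\begin{proof}
By Lemma \ref{count}, some nonzero $x\in J\{p'\}$ avoids $\Theta$. It suffices to show that $\cH_x$ has infinite monodromy, for then we can take $U=\Ker x$. If the monodromy is finite, the slopes are constant. By Proposition \ref{ordinary}, $x$ then avoids the theta divisor of every closed fiber.

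Pull back to a smooth projective curve over which the family $\pi$ is still non-isotrivial. Let $\cL$ be the torsion line bundle defined by $x$ on the total space. A power of Frobenius gives $F^{m*}R^1\pi_*\cL\cong R^1\pi_*\cL$, so this vector bundle has degree $0$. By Riemann--Roch, its degree equals that of $R^1\pi_*\mathcal{O}$. The latter is negative, by Torelli's theorem and the ampleness of the Hodge line bundle \cite[Chapter V]{FC}. This is a contradiction.
\end{proof}

Fix an open characteristic $U_0\subset\Delta$ such that $C_{U_0}$ is not hyperelliptic and the monodromy on $H^1(U_0,\Q_l)$ is infinite. Let $\mathcal{Z}\subset\Out(\Delta)$ be the centralizer of the image of $\pi_1(V)$.

\begin{lem}\label{compatible}
An automorphism $\alpha$ of $\Delta$ with class in $\mathcal{Z}$ restricts to a $\Theta$-compatible automorphism of $U_0$.
\end{lem}

\begin{proof}
For $U\subset U_0$, let $E_U\subset\Theta_U$ be the closure of the set of those $x\in J_U\{p'\}$ which lie on the theta divisor of the geometric generic fiber.

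We show that $E_U$ is negligible. As in \cite{PS,T4}, we use the Manin--Mumford theorem in characteristic $p$ \cite{Hr,PR}. It says the following. Let $Z$ be a subvariety of an abelian variety $A$ over $\Kb$, and suppose that $Z\cap A\{p'\}$ is dense in $Z$. Then the abelian subvariety of $A/\mathrm{Stab}(Z)$ generated by the image of $Z-Z$ is isogenous to one defined over $k$.

If $E_U$ were not negligible, the Jacobian $A$ of the generic covering defined by $U$ would contain such a $Z$ which is a divisor with ample pull-back to the generic Jacobian $A_0$ of $U_0$. Indeed, specialization preserves dimensions and divisor classes, and effective divisors on abelian varieties are nef. The map $A_0\to A/\mathrm{Stab}(Z)$ would have finite kernel. The image of $Z$ is an ample divisor in this quotient, which has dimension at least $2$, so its differences generate the quotient. Thus $A_0$ would be isogenous to a constant abelian variety. This contradicts the choice of $U_0$.

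Now suppose that $0\neq x\in J_U\{p'\}$ avoids $E_U$ and that $\alpha_*x$ avoids $\Theta_{\alpha U}$. We must show that $x\notin\Theta_U$. Since $\Pi=\Aut(\Delta)\times_{\Out(\Delta)}\pi_1(V)$, the automorphism $\alpha$ extends to $\Pi$ over $\pi_1(V)$. Hence $\cH_x\cong\cH_{\alpha_*x}$ on a covering $V_1$.

Descend both sheaves to a finite field, so large that their irreducible constituents are geometrically irreducible. If $\mathcal{W}_j$ are the constituents of $\cH_{\alpha_*x}$, those of $\cH_x$ are twists of the $\mathcal{W}_j$ by constant characters. Let $v_1\in V_1$ be the base point over $v$, and let $v_2$ be a general closed point. Both $x$ and $\alpha_*x$ avoid the theta divisors at $v_2$.

By Proposition \ref{ordinary}, the slopes of $\mathcal{W}_j$ at $v_1$ and at $v_2$ lie in $\{0,1\}$. They have the same sum at the two points, because $\det\mathcal{W}_j$ has finite geometric monodromy \cite[1.3.4]{Del}. So $\mathcal{W}_j$ has the same slopes at $v_1$ and $v_2$. The same then holds for its constant twists, and hence for $\cH_x$. By Proposition \ref{ordinary} again, $x$ avoids $\Theta_U$.
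\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}.2]
Let $\phi$ be the given outer isomorphism. After a Frobenius twist, $C'$ extends to a proper hyperbolic curve $\cC'$ over a dense open $V^\circ\subset V$. Descend $V,v,\cC,\cC'$ to $\F_q$, and let $K_0$ be the function field of the model of $V$. Using $\phi$, the two curves give homomorphisms $\rho,\rho':G_{K_0}\to\Out(\Delta)$ which agree on the normal subgroup $G_K$.

Let $\sigma\in G_{K_0}$ lift the Frobenius at $v$, and put $\varphi=\rho(\sigma)$ and $\psi=\rho'(\sigma)$. Then $\varphi$ is the Frobenius of $\cC_v$, it normalizes $\mathcal{Z}$, and $\varphi^{-1}\psi\in\mathcal{Z}$. Both $\varphi$ and $\psi$ act on $H^2$ through the cyclotomic character. Elements of $\overline{\langle\varphi\rangle}$ come from automorphisms of the full group $\pi_1(\cC_v)$, so they preserve avoidance of theta divisors. By Lemma \ref{compatible}, Theorem \ref{rigid} applies to $O=\overline{\langle\varphi\rangle}\mathcal{Z}$. After enlarging $q$, we therefore have $\rho=\rho'$.

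We finish by the method of Stix \cite{St1}. For each $w\in V^\circ(k)$, Proposition \ref{finite} shows that the specialization of $\phi$ is induced by an isomorphism of schemes $u_w:\cC'_w\to\cC_w$. By (\ref{eps}), $\epsilon=\epsilon(u_w)$ is independent of $w$. Choose a rational function on the coarse moduli space over $\F_p$ whose pull-backs $a,a'$ by $\cC,\cC'$ are defined, with $a$ non-constant. Restrict them to a curve $T\subset V^\circ$ on which they are regular and $a$ is non-constant. Then $a'(w)=a(w)^{p^\epsilon}$ for all $w\in T(k)$.

For large and sufficiently divisible $n$, take $i\equiv\epsilon\pmod n$ with $|i|\leq n/2$. The function $a'-a^{p^i}$, or $a'^{p^{-i}}-a$ if $i<0$, has $O(p^{n/2})$ poles and vanishes on $T(\F_{p^n})$. So it is zero, and $\epsilon=i\in\Z$.

After twisting one of the curves by Frobenius, we may assume that $\epsilon=0$. Shrink $V^\circ$ so that $\Isom_{V^\circ}(\cC',\cC)$ is finite \'etale. Then $u_w$ is the specialization of a $\Kb$-isomorphism inducing $\phi$. This isomorphism is unique, so it is $G_K$-invariant.
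\end{proof}

Taking $C'=\cC_K$, we have $a'=a$ and hence $i=0$. Thus
\begin{equation}\label{centralizer}
\text{the centralizer $\mathcal{Z}$ is finite.}
\end{equation}

\section{The case of arbitrary dimension}\label{higher}

\begin{proof}[Proof of Proposition \ref{product}]
By induction on $n=\dim Y$, we construct a Galois covering $Y'$ such that each $Y'_i$ is a product of iterated Kodaira fibrations and each step has the form
\begin{equation}\label{step}
Y'_i=\cC\times Q\to P\times Q=Y'_{i-1}.
\end{equation}
Here either $P$ is a point, or $P$ is one of the factors and $\cC\to P$ is non-isotrivial.

Suppose that $Y'_{n-1}\to Y_{n-1}$ has been constructed. In $\pi_1(Y'_{n-1})$, the intersection of the open normal subgroups of index at most $m$ is characteristic, and it is the product of the corresponding subgroups of the factors. Passing to such a subgroup preserves (\ref{step}) and the Galois property. So we may assume that the curve $Y'=Y\times_{Y_{n-1}}Y'_{n-1}$ has a level structure, and is classified by a morphism $\mu$ from $Y'_{n-1}$ to a fine moduli scheme.

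If $\mu$ is constant, we are done. Otherwise $\mu$ is non-constant on some $P\times\{y\}$, where $Y'_{n-1}=P\times Q$ and $P$ is a factor. The outer monodromy of $\pi_1(Q)$ commutes with that of $\pi_1(P)$, so it is finite by (\ref{centralizer}). By Lemma \ref{infinite}, $\mu$ is constant on every $\{x\}\times Q$. So $\mu$ factors through $P$, which gives (\ref{step}).

An element $\gamma$ of the Galois group acts on every $Y'_i$. Suppose that it acts factor by factor on $P\times Q$ in (\ref{step}). Its lift to $\cC\times Q$ is given by a $P$-morphism $P\times Q\to\Isom_P(\cC,\gamma^*\cC)$. The target is finite over $P$, so this morphism factors through $P$. Thus $\gamma$ acts factor by factor on $Y'_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{construct}]
Let $P=B_m\to\dots\to B_1$ be a sequence as in Definition \ref{poly}. We construct morphisms of schemes $X\to B_i$ inducing $\pi_1(X)\to\pi_1(B_i)$, by induction on $i$. We write $b_1$ for the first $l$-adic Betti number.

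\emph{Step 1: the first curve.} Let $Y'$ be a covering of $Y$, with Stein factorization $Y'\to B_1'\to B_1$. For open $U\subset\pi_1(B'_1)$, the Leray spectral sequence gives
\begin{equation}\label{bound}
b_1(Y'_U)\leq2g_U+c,
\end{equation}
where $c$ is the first Betti number of a fiber of $Y'\to B_1'$. The same bound holds for the corresponding coverings of $X$. By Proposition \ref{fibration}, $\pi_1(X)\to\pi_1(B_1)$ factors through a fibration $X\to C$ and a surjection $\beta:\pi_1(C)\to\pi_1(B_1)$, where $C$ and $B_1$ have the same genus.

Let $H\subset\pi_1(C)$ be open. Apply (\ref{bound}) to the covering defined by $H$. It gives $2g_{H\cap\beta^{-1}U}\leq2g_U+c$ for all open $U\subset\beta(H)$. Dividing by $[\beta(H):U]$ and letting $U$ shrink, we get $g_H\leq g_{\beta(H)}$. So $H$ and $\beta(H)$ have the same index, and $\Ker\beta\subset H$. Hence $\beta$ is an isomorphism. Theorem \ref{curves}.1 now gives the morphism $X\to C\cong B_1$.

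\emph{Step 2: the generic fiber.} Suppose that $f:X\to B=B_i$ has been constructed, and put $\cC=B_{i+1}$. Change the $k$-structure of $X$ so that $f$ is $k$-linear. Let $K$ be the perfect closure of $k(B)$, and put $\Delta=\pi_1(\cC_{\Kb})^{p'}$.

Let $X'$ and $Y'$ be corresponding coverings, and let $Y'\to B'\to B$ be the Stein factorization. Then $f$ lifts to $X'\to B'$. Apply Lemma \ref{fibers} first to $Y'\to B'$ and then to $X'\to B'$. It shows that
\begin{equation}\label{same}
H^*(X'_b,\F_l)\cong H^*(Y'_b,\F_l)\quad\text{for every geometric point $b$ of $B'$.}
\end{equation}
In particular, all $X'_b$ are nonempty and connected. So $\pi_1(X_{\Kb})$ surjects onto $\Ker(\pi_1(X)\to\pi_1(B))$, and hence onto $\Delta$ by (\ref{hes}).

The generic fiber of $f$ is normal. So the normalization $Z$ of $(X_{\Kb})_{\mathrm{red}}$ is universally homeomorphic to $X_{\Kb}$, and we get a surjection $\psi:\pi_1(Z)\to\Delta$. For open $U\subset\Delta$, choose an open subgroup of $\pi_1(\cC)^{(p')}$ meeting $\Delta$ in $U$, and apply (\ref{same}) to the coverings it defines. Since $Y\to\cC$ is smooth and proper, we obtain $b_1(Z_U)\leq2g_U+c'$ with $c'$ independent of $U$.

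Proposition \ref{fibration} gives a fibration $Z\to C$ and a surjection $\pi_1(C)^{p'}\to\Delta$. The two groups are isomorphic and finitely generated, so this surjection is an isomorphism. The action of $G_K$ preserves the line $\psi^*H^2(\Delta,\Q_l)$, which characterizes the fibration. So the fibration descends to $K$, and the isomorphism is $G_K$-equivariant.

By Theorem \ref{curves}.2, a Frobenius twist of the descended curve is isomorphic to $\cC_K$. After composing $f$ with a power of Frobenius, we obtain a $B$-rational map $u:X\dashrightarrow\cC$ which is defined on the generic fiber and induces $\psi$. Since $\Delta$ is center-free, $u$ and $\phi$ induce the same outer homomorphism from the fundamental group of the generic fiber to $\pi_1(\cC)^{(p')}$.

\emph{Step 3: extension.} Let $\tilde X$ be the normalization of the closure of the graph of $u$ in $X\times_B\cC$. By Step 2, $\pi_1(\tilde X)\to\pi_1(\cC)^{(p')}$ factors through $\pi_1(X)$. A curve in $\tilde X$ contracted in $X$ would dominate a fiber of $\cC\to B$. Its fundamental group would then have open image in $\Delta$, which is impossible. So $\tilde X=X$ by Zariski's main theorem, and $u$ is a morphism.

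\emph{Step 4: the full fundamental group.} Let $\cC'\to\cC$ be any Galois covering, with group $G$ and Stein factorization $\cC'\to B'\to B$. Let $X'\to X$ be the $G$-covering corresponding to it under $\phi$. Steps 2 and 3 apply to $X'\to B'$ and $\cC'$. They give a $B'$-morphism $u'$ from the perfection of $X'$ to $\cC'$.

By Lemma \ref{unique}.1, $u'$ is the only $B'$-morphism which induces, on $H^1$ of the geometric generic fibers, the map defined by $\phi$. The same lemma shows that $u'$ lifts $u$. The maps defined by $\phi$ are compatible with $G$, as is $X'\to B'$, so uniqueness makes $u'$ equivariant. Thus $X'\cong u^*\cC'$ as $G$-torsors. This holds for every $\cC'$, so $u$ induces the given outer homomorphism $\pi_1(X)\to\pi_1(\cC)$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Appendix 1: Points which avoid a subvariety}
In this section we prove Proposition \ref{avoid}. Points with prescribed primary parts on a subvariety were constructed by Anderson and Indik \cite{AI}. Galois conjugates of torsion points are used in related ways in \cite{Box} and \cite{BKT}. We need in addition to control a whole orbit under multiplication by $p$.

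Throughout, $A$ is an abelian variety of dimension $d\geq1$ over $\F_q$, and $E\subsetneq A_k$ is closed. For a finite set of primes $S$, the order of the image of Galois on the $S$-primary torsion involves only finitely many primes. Hence
\begin{equation}\label{nogrowth}
A(\F_{q^n})[S^\infty]=A(\F_q)[S^\infty]\quad\text{for all $n$ prime to a suitable integer.}
\end{equation}

\begin{lem}[cf.\,\cite{Ra1}]\label{count}
For $n$ prime to $p$, $E$ contains $O(n^{2d-2})$ points of $A[n]$. So all but $O(n^{2d-1})$ points of $A[n]$ avoid $E$.
\end{lem}

\begin{proof}
We may assume that $E$ is a divisor. In a fixed projective embedding, take a linear section $T$ of dimension $1$ through $0$ with no component in $[n]E$. Then $[n]^{-1}T$ contains $A[n]$ and meets $E$ properly. The intersection number is $n^{2d-2}(T\cdot E)$.
\end{proof}

\begin{lem}\label{sumset}
Given $n_0\geq1$, some point of $A(\F_{q^n})$, with $n$ prime to $n_0$, avoids $E$.
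\end{lem}

\begin{proof}
Let $\varphi$ be the Frobenius. For large primes $e$, (\ref{nogrowth}) shows that there are $\gg q^{ed}$ points $\varphi x-x$ with $x\in A(\F_{q^e})\cap A\{p'\}$. There are only countably many closed subsets of $A_k$. So we can choose distinct primes $e_j\nmid n_0$ and points $x_j\in A(\F_{q^{e_j}})\cap A\{p'\}$ such that every tail of the sequence $\delta_j=\varphi x_j-x_j$ is Zariski dense.

For $c\in(\ZZ')^\times$, put $E_0(c)=E$ and $E_m(c)=E_{m-1}(c)\cap(E_{m-1}(c)-c\delta_m)$. This decreasing sequence stabilizes. Its final value is invariant under $c\delta_m$, hence under $\delta_m$, for all large $m$. So the final value is empty. Each $E_m(c)$ is locally constant in $c$. By compactness, there is one $m$ with $E_m(c)=\emptyset$ for all $c$.

Put $x=x_1+\dots+x_m$. Every point $x+\sum_{j\in I}\delta_j$, for $I\subset\{1,\dots,m\}$, is a Galois conjugate of $x$. We may assume from the start that $E$ is defined over $\F_q$. Then $p^ix\in E$ would imply $p^ix\in E_m(p^i)=\emptyset$.
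\end{proof}

Write $\Res_e$ for base change to $\F_{q^e}$ followed by Weil restriction to $\F_q$. Put $A^{[e]}=(\Res_eA)/A$, which is geometrically $A^e$ modulo the diagonal. If $E$ is defined over $\F_q$, let $E^{[e]}$ be the image of $\Res_eE$ in $A^{[e]}$. For $n$ prime to $e$ and $x\in A(\F_{q^{en}})=(\Res_eA)(\F_{q^n})$,
\begin{equation}\label{weil}
\text{if the image of $x$ in $A^{[e]}$ avoids $E^{[e]}$, then $x$ avoids $E$.}
\end{equation}

\begin{lem}\label{lift}
Let $\tau:T\to A$ be a dominant, generically finite morphism from a geometrically integral variety over $\F_q$. Given $n_0\geq1$, there is $t\in T(\F_{q^n})$, with $n$ prime to $n_0$, such that $\tau(t)$ avoids $E$.
\end{lem}

\begin{proof}
We shrink $T$ freely. Let $A'\to A$ be the maximal \'etale covering through which $\tau$ factors. By the theorems of Lang and Serre--Lang, it has the form $x\mapsto\beta(x)+b$, with $\beta$ an isogeny and $b\in A(\F_q)$. Replace $A$ by $A'$ and $E$ by the finite union $\bigcup_i\beta^{-1}(E-p^ib)$. We may then assume that $k(T)/k(A)$ has no nontrivial subextension \'etale over $A$, and that $E$ is defined over $\F_q$.

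Let $G$ be the geometric monodromy group of the separable part of this extension, acting on a fiber $\Omega$. Let $I\subset G$ be generated by the inertia groups along divisors. By purity of the branch locus, $I$ is transitive on $\Omega$.

Take a prime $e>d$ with $e\nmid n_0$. Then $E^{[e]}\neq A^{[e]}$, since $e(d-1)<(e-1)d$. The geometric fiber of $\Res_eT\to A^{[e]}$ over the class of $(u_1,\dots,u_e)$ is the fiber product over $A$ of the maps $\tau-u_j$. For general $u_j$, their branch divisors have no common components. The monodromy group of the fiber product then contains $I^e$, which is transitive on $\Omega^e$. So the fibers are geometrically irreducible outside a proper closed subset $E'$.

By Lemma \ref{sumset}, some $u\in A^{[e]}(\F_{q^m})$, with $m$ prime to $en_0$, avoids $E^{[e]}\cup E'$. By the Lang--Weil estimate, the fiber over $u$ has a point over $\F_{q^{mm'}}$ for every large prime $m'$. It gives $t\in T(\F_{q^{emm'}})$, and (\ref{weil}) applies.
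\end{proof}

\begin{prop}\label{avoid}
Suppose that $d\geq2$. Let $S\ni p$ be a finite set of primes, and let $s\notin S$ be a prime not dividing $d\,[\F_q:\F_p]$. Let $D\subset A_k$ be a $\Gamma_s$-stable irreducible ample divisor, and let $W\subset A_k$ be closed of codimension at least $2$. Then some $y\in D(k)^{\Gamma_s}$ has order prime to $S$ and avoids $W$.
\end{prop}

\begin{proof}
Let $M$ have all its prime factors in $S$. The group $A[M](k)$ is transitive on the irreducible components of $[M]^{-1}D$, so their number $\nu$ is prime to $s$. Divide by the open subgroup scheme of $A[M]$ whose points stabilize a component. This gives an \'etale isogeny of degree $\nu$ onto $A$, under which $D$ pulls back to a sum of $\nu$ translates of a divisor $D_1$. Thus $\nu(D^d)=\nu^d(D_1^d)$, and $\nu$ is bounded independently of $M$.

The inverse limit of these sets of components is therefore finite, of cardinality prime to $s$. So $\Gamma_s$ has a fixed point in it. After an extension of $\F_q$ of degree prime to $s$, every $[M]^{-1}D$ has a geometrically irreducible component defined over $\F_q$.

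Now let $M$ be the $S$-part of $|A(\F_{q^d})|$, and let $D'$ be such a component. Enlarge $W$ so that it is defined over $\F_q$. Any $d$ translates of $D$ meet. So the morphism $\Res_dD'\to A^{[d]}$ induced by $[M]$ is surjective, and both sides have dimension $d(d-1)$. On the other hand, $\dim W^{[d]}\leq d(d-2)$.

Lemma \ref{lift} and (\ref{weil}) give $y'\in D'(\F_{q^{dn}})$, with $n$ prime to any prescribed multiple of $ds$, such that $y=My'$ avoids $W$. This $y$ lies on $D$ and is fixed by $\Gamma_s$. By (\ref{nogrowth}) over $\F_{q^d}$, we can arrange that its order is prime to $S$.
\end{proof}

\section{Appendix 2: Frobenius eigenvalues up to roots of unity}
Booher and Voloch recover a curve from the $L$-functions of its unramified characters (cf.\,\cite{BV}, \cite{Vol}). In our situation the eigenvalues are known only up to roots of unity of uncontrolled order. We remove these by comparing a character $\chi$ with its Galois conjugate $\chi^b$.

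\begin{prop}\label{Lfunction}
Let $C$ be a non-hyperelliptic proper hyperbolic curve over $k$, and $S$ a finite set of primes. Let $\rho_1,\rho_2$ be irreducible representations of $\pi_1(C)$ over $\overline{\Q}$, with finite image and of the same dimension. Suppose that, for every character $\chi$ of order prime to $S$, the Frobenius eigenvalues on $H^1(C,\rho_1\otimes\chi)$ and $H^1(C,\rho_2\otimes\chi)$ agree up to roots of unity. Then $\rho_1\cong\rho_2$.
\end{prop}

Fix $\overline{\Q}_l\cong\mathbb{C}$. For an abelian variety $A$ over $\F_q$ and a character $\chi$ of $A(\F_{q^n})$, let $\cL_\chi$ be its Lang sheaf. Below, ``almost all $\chi$'' means all but a proportion tending to $0$ as $n\to\infty$.

\begin{thm}[{Forey--Fres\'an--Kowalski \cite[Chapters 2--4]{FFK}}]\label{equi}
Let $M_1,\dots,M_a$ be geometrically simple perverse sheaves on $A$, pure of weight $0$. There are integers $r_i$ and a closed subgroup $\mathcal{K}\subset\prod\mathrm{U}(r_i)$ with the following properties.
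\begin{enumerate}
\item For almost all $\chi$, $H^*(A_k,M_i\otimes\cL_\chi)$ is concentrated in degree $0$ and has dimension $r_i$. The tuple $\Phi(\chi)=(\Phi_i(\chi))_i$ of semisimplified Frobenius classes is conjugate to an element of $\mathcal{K}$.
\item For a continuous class function $\xi$ on $\prod\mathrm{U}(r_i)$, the mean of $\xi(\Phi(\chi))$ over these $\chi$ converges to $\int_{\mathcal{K}}\xi$ in the Ces\`aro sense in $n$.
\end{enumerate}
\end{thm}

The group $\mathcal{K}$ is a maximal compact subgroup of the arithmetic Tannakian group of $\bigoplus M_i$. We compute it by the fourth moment method of Larsen and Katz (cf.\,\cite[Section 11.1]{FFK}).

\begin{proof}[Proof of Proposition \ref{Lfunction}]
Suppose that $\rho_1\not\cong\rho_2$. Descend $C$ and an embedding $\iota:C\to J$ to $\F_q$. Enlarging $q$, extend the $\rho_i$ to representations of the arithmetic fundamental group with finite images, of exponent dividing $m$. Put $r=(2g-2)\dim\rho_1$, and note that $g\geq3$.

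Let $b\equiv1\pmod m$ be a large prime; in particular $b>r^2+1$ and $b\nmid p\,|J(\F_q)|$. Put $\rho_3=\rho_1$, $\rho_4=\rho_2$, and $(b_1,b_2,b_3,b_4)=(1,1,b,b)$. The map $[b_i]\iota$ is finite and birational onto its image. So Theorem \ref{equi} applies to $M_i=([b_i]\iota)_*\rho_i[1](1/2)$. The class $\Phi_i(\chi)\in\mathrm{U}(r)$ is the normalized Frobenius on $H^1(C,\rho_i\otimes\chi^{b_i})$. Write $t_i(\chi)$ for its trace.

\emph{Step 1: moments.} We claim that, as $n\to\infty$,
\begin{equation}\label{moment}
\text{the mean of $|t_i(\chi)|^2|t_j(\chi)|^2$ tends to $2$ if $i=j$, and to $1$ otherwise.}
\end{equation}
Put $Q=q^n$, and let $\tau_i$ be the trace function of $\rho_i$. Only boundedly many $\chi$ make $\rho_i\otimes\chi^{b_i}$ geometrically trivial. They contribute $O(Q^{2-g})$ to the corresponding mean of character sums. By orthogonality, our mean is therefore, up to $o(1)$,
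$$Q^{-2}\sum\tau_i(x_1)\overline{\tau_i(x_2)}\tau_j(x_3)\overline{\tau_j(x_4)},$$
the sum being over $x_1,\dots,x_4\in C(\F_Q)$ with $b_i(x_1-x_2)=b_j(x_4-x_3)$.

The solutions contain the surface $\{x_1=x_2,\ x_3=x_4\}$. If $b_i=b_j$, they also contain $\{x_1=x_4,\ x_2=x_3\}$. We check that the remaining solutions have dimension at most $1$. Since $C$ is not hyperelliptic, $\mathrm{Sym}^2C$ injects into $J$, with image $W_2$.

If $b_i=b_j$, the remaining solutions lie over the sets $W_2\cap(W_2+\eta)$ with $0\neq\eta\in J[b]$. These have dimension at most $1$, because a translation stabilizing $W_2$ would stabilize $W_{g-1}$.

If $b_i\neq b_j$, note that the difference map is injective off the diagonal. So it suffices to show that the surface $\Sigma=C-C$ satisfies $[b]\Sigma\neq\Sigma$. Otherwise $[b]$ would have degree $b^4$ on $\Sigma$, and $b^4$ points of $J[b]$ would stabilize $\Sigma$. But $\Sigma$ generates $J$, so its stabilizer has dimension at most $1$ and contains only $O(b^2)$ such points.

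By Chebotarev's theorem, $Q^{-1}\sum_x\tau_i(x)\overline{\tau_j(x)}$ tends to $1$ if $\rho_i=\rho_j$ and to $0$ otherwise. This proves (\ref{moment}).

\emph{Step 2: the image of $\mathcal{K}$ in each factor $\mathrm{PU}(r)$ is infinite.} Let $n$ run over large primes, so that $\chi\mapsto\chi^b$ is bijective by (\ref{nogrowth}). Suppose that one image is finite, of exponent $m'$. Then for some $i\in\{1,2\}$ and almost all $\chi$, the ratios of eigenvalues of $\Phi_i(\chi)$ lie in $\mu_{m'}$. So $|t_i(\chi)|^2\in\Q(\mu_{m'})$.

Take a large prime $b'\equiv1\pmod{mm'}$. For large prime $n$, the order of $\chi$ is prime to $b'$. Galois conjugation of $L$-functions then gives $|t_i(\chi^{b'})|^2=|t_i(\chi)|^2$. This contradicts (\ref{moment}) with $b'$ in place of $b$.

\emph{Step 3: $\mathcal{K}$ contains $\mathrm{SU}(r)^4$.} By (\ref{moment}), the four representations $\mathfrak{sl}_r$ of $\mathcal{K}$ are irreducible and pairwise non-isomorphic. The image of the complexified Lie algebra of $\mathcal{K}$ in their sum is a subrepresentation. It has nonzero projection to each summand by Step 2, so it is the whole sum. Taking commutators proves the claim.

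\emph{Step 4: the contradiction.} Let $\mathcal{R}\subset\mathrm{U}(r)^4$ be the closed set of tuples having eigenvalues $z_1,\dots,z_4$, one from each entry, with
$$(z_2/z_1)^b=z_4/z_3.$$
It is the zero set of a real analytic function. Varying the fourth entry shows that it contains no coset of $\mathrm{SU}(r)^4$. By Step 3, it has measure $0$ in $\mathcal{K}$.

Let $\chi$ be as in Theorem \ref{equi}.1, of order prime to $S\cup\{b\}$. By hypothesis, $\Phi_1(\chi)$ and $\Phi_2(\chi)$ have eigenvalues whose ratio $\zeta=z_2/z_1$ is a root of unity. It has degree at most $r^2$ over the field $\Q(\mu_m,\chi)$, which is unramified at $b$. So its order is prime to $b$. Apply an automorphism of $\overline{\Q}$ which raises roots of unity of order prime to $b$ to the $b$-th power. It carries the $L$-function of $\rho_i\otimes\chi$ to that of $\rho_i\otimes\chi^b$, and $\zeta$ to $\zeta^b$. Hence $\Phi(\chi)\in\mathcal{R}$.

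By (\ref{nogrowth}), for $n$ in a set of positive density, the proportion of such $\chi$ is bounded away from $0$. This contradicts Theorem \ref{equi}.2.
\end{proof}

\section{Appendix 3: Fibrations over curves}
The following is an $l$-adic substitute for the theorem of Siu and Beauville on surjections onto surface groups (cf.\,\cite{Siu}). Cohomology has coefficients in $\Q_l$, and Tate twists are omitted.

\begin{prop}\label{fibration}
Let $Z$ be a normal projective variety over an algebraically closed field of characteristic $p$. Let $\Delta$ be as in Section \ref{review}, of genus $g$, and let $\psi:\pi_1(Z)\to\Delta$ be a surjection. Write $Z_U$ for the covering defined by an open $U\subset\Delta$. Suppose that $b_1(Z_U)-2g_U$ is bounded. Then $\psi$ factors through a morphism $u:Z\to C$ to a smooth projective curve of genus $g$, with $u_*\mathcal{O}_Z=\mathcal{O}_C$. A curve in $Z$ is contracted by $u$ if and only if $\psi^*H^2(\Delta)$ vanishes on it.
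\end{prop}

\begin{proof}
Let $\omega$ span $\psi^*H^2(\Delta)$, and denote its pull-backs by the same letter. Regard $H^1(U)$ as a subspace of $H^1(Z_U)=H^1(\Alb Z_U)$. Then $\omega$ spans the image of $H^2(U)$, and $\omega\cup H^1(U)=0$ and $\omega^2=0$.

Choose $U_1$ with $b_1(Z_{U_1})-2g_{U_1}$ maximal, and an open normal $U_2\subsetneq U_1$. By maximality, $U_1/U_2$ acts trivially on $H^1(Z_{U_2})/H^1(U_2)$. Let $A$ be the quotient of $\Alb Z_{U_2}$ by the image of $\sum_{\gamma\in U_1/U_2}\gamma$. Then $H^1(A)\subset H^1(U_2)$, and $A\neq0$ because $g_{U_2}>g_{U_1}$.

Pull back an ample line bundle from $A$, and take its norm to $Z$. The result is semiample and not numerically trivial, and its class is a multiple of $\omega$. Since $\omega^2=0$, it defines a fibration $u:Z\to C$ over a curve, which contracts exactly the stated curves. Let $Z_U\to C_U\to C$ be the Stein factorization. The class of a fiber of $Z_U\to C_U$ is a nonzero multiple of $\omega$.

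We show that $H^1(U)\subset H^1(C_U)$. We may assume that $\dim Z\geq2$. Cut a fiber by general hyperplanes to get an effective $1$-cycle $T$. Let $A_T\subset\Alb Z_U$ be generated by the Jacobians of its normalized components. The pairing $\int_Ta\cup a'$ comes from a polarization of the dual of $A_T$, so its radical is $H^1(\Alb Z_U/A_T)$. This radical contains $H^1(U)$, because $\omega\cup H^1(U)=0$.

The map $Z_U\to\Alb Z_U/A_T$ contracts the components of $T$. Intersecting with the pull-back of an ample class, we see that it contracts every component of every fiber of $Z_U\to C_U$. So it factors through $C_U$, which proves the inclusion.

For normal $U$, the group $\Delta/U$ acts faithfully on $H^1(U)$. Hence it acts faithfully on $C_U$, with quotient $C$. Put
$$e(U)=\frac{g(C_U)-1}{[\Delta:U]}.$$
By the Hurwitz formula, $e(U)$ does not decrease as $U$ shrinks. The inequalities $2g_U\leq2g(C_U)\leq b_1(Z_U)$ show that $e(U)\geq g-1$ and that $e(U)\to g-1$. So $e(U)=g-1$ for all $U$. Thus $C$ has genus $g$ and every $C_U\to C$ is \'etale. Then $Z_U=Z\times_CC_U$, so $\psi$ factors through $\pi_1(C)$.
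\end{proof}

\end{document}
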